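\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm}

\newcommand{\rmd}{\mathrm{d}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\rmL}{\mathrm{L}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\cleq}{\preccurlyeq}
\newcommand{\cgeq}{\succcurlyeq}
\newcommand{\ceq}{\approx}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newcounter{point}[section]
\newcommand{\point}{\stepcounter{point}\paragraph{(\roman{point})}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\title{Sharp rates of streamline averaging for convection diffusion in flows with separatrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

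\begin{document}

\maketitle

\begin{abstract}
We determine how fast a scalar with small diffusivity $\alpha$ becomes constant along the streamlines of a steady two-dimensional flow. The stream function is a Morse function, saddles being allowed, and the period of the orbits may degenerate to any finite order $m$. The averaging time is then of exact order $\alpha^{-m/(m+2)}$, which for the cellular flow is $\alpha^{-1/2}$. Afterwards the solution follows the Freidlin-Wentzell equation, with an error estimate in operator norm. Away from centres and shearless orbits we obtain the Rhines-Young time $\alpha^{-1/3}$, uniformly across separatrices. The proof uses a Hilbert transform along the flow as a test function.
\end{abstract}

\section*{Introduction}

A scalar with small diffusivity $\alpha$, carried by a steady incompressible flow with closed streamlines, is expected to relax in two stages. First it becomes nearly constant on each streamline. Then the averages diffuse across the streamlines, on the time scale $1/\alpha$. The second stage is described by the averaging principle of Freidlin and Wentzell \cite{FreWen94}. For the first, Rhines and Young \cite{RhiYou83} predicted a duration $\alpha^{-1/3}$ where neighbouring orbits have different periods. This paper is about the duration of the first stage.

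For parallel and circular flows sharp rates are known, see \cite{BedCot17}, \cite{CotDol20}, \cite{Wei21} and \cite{CotGal23}. There, averaging along streamlines commutes with the Laplacian. For general stream functions, Bru\`e, Coti Zelati and Marconi \cite{BruCotMar24} show that the rate of enhanced dissipation cannot exceed $\alpha^{1/3}$, and that for the cellular flow $\sin x \sin y$ it cannot exceed $\alpha^{1/2}$. Their lower bound for that flow is deduced from a mixing estimate and leaves a gap in the exponent. Model problems in which the average is decoupled from the remainder are analysed in \cite{Vuk21} and by Dolce, Johansson and Sorella \cite{DolJohSor24}. The latter paper also treats the full equation, for a class of flows with one centre and no saddle, which includes perturbations of circular flows. We know of no sharp result for the full equation in the presence of a saddle. On the torus every Morse function has saddles.

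We settle this question for Morse stream functions whose period function degenerates to at most finite order. On the flat torus this covers all real analytic Morse functions. Let $m$ be the largest order, as defined in \S \ref{sec:setup}. If $u$ is the solution with initial value $u_0$, and $\overline u$ solves the averaged equation, starting from the streamline average of $u_0$, we prove:
\begin{equation*}
\| u(t) - \overline u(t) \|_{\rmL^2} \leq C \left( \exp(-c\, \alpha^{m/(m+2)} t) + |\log \alpha|^4\, t^{-1/2} \right) \| u_0 \|_{\rmL^2}.
\end{equation*}
The exponent $m/(m+2)$ is optimal (Theorem \ref{theo:main}). For the cellular flow $m = 2$, so the upper bound of \cite{BruCotMar24} gives the true time scale. We also obtain sharp local rates, in a time-integrated sense (Theorem \ref{theo:local}).

The main idea is taken from Christiansen, Halvorsen and S\o rensen \cite{ChrHalSor14}, who build on \cite{BaiBre83}. To prove stability of an upwind finite element method, they regard the streamline variable as a time and test the equation with a Hilbert transform in that variable, modified so as to be an admissible test function. The convective term, which is invisible in the energy identity, then controls half a derivative along the flow, whatever the viscosity. We do the same along closed streamlines. The admissible version of the Hilbert transform is then a smoothed sign multiplier. Such multipliers are used in \cite{Wei21}, \cite{CotGal23} and \cite{DolJohSor24}, and away from separatrices our argument is close to theirs.

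Near a separatrix the Fourier coefficients along streamlines, including the average, do not inherit $\rmH^1$ regularity. Our main new step is to build the Hilbert transform from integrals over one fixed piece of each orbit, which stays away from the saddles. The same integrals lead to the comparison with the averaged equation. We do not treat degenerate critical points, and we have not tried to optimize the logarithm.

The plan is the following. In \S \ref{sec:setup} we describe the equation and the geometry of the flow. In \S \ref{sec:regular} we introduce the Hilbert transform and apply it away from separatrices. In \S \ref{sec:sing} we prove the estimates needed near separatrices. In \S \ref{sec:av} these are combined into resolvent bounds and then into the two theorems.

\section{\label{sec:setup} Problem setup}

Let $U$ be a smooth, compact, connected and oriented Riemannian surface, for instance a flat torus or the closure of a smooth planar domain. Let $\psi$ be a smooth real function on $U$ with non-degenerate critical points. If $U$ has a boundary, we suppose that $\psi$ is constant on each boundary component and has no critical point there. We put $\beta = \nabla^\perp \psi$ and consider:
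\begin{equation}
\dot u + L u = 0, \qquad L = B - \alpha \Delta, \qquad B = \beta \cdot \nabla .
\end{equation}
The domain $D$ of $L$ consists of the functions in $\rmH^2(U)$ with zero normal derivative on $\partial U$.

Functions are complex valued. The $\rmL^2(U)$ product $\langle \cdot, \cdot \rangle$ is linear in its first argument, with norm $\| \cdot \|$, and $\| \cdot \|_W$ is the norm of $\rmL^2(W)$. Since $B$ is skew-symmetric we have:
\begin{equation}\label{eq:energy}
\re \langle L u, u \rangle = \alpha \| \nabla u \|^2 .
\end{equation}
The operator $L$ has compact resolvent, and $e^{-tL}$ is an analytic semigroup, with norm at most $1$ for $t \geq 0$.

Throughout, $0 < \alpha \leq \alpha_0$, where $\alpha_0$ is small enough in terms of $U$ and $\psi$, and we put $\Lambda = |\log \alpha|$. We write $X \cleq Y$ when $X \leq CY$ with $C$ depending only on $U$, $\psi$ and the decomposition into bands fixed below. We write $X \ceq Y$ when this holds in both directions.

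\paragraph{Streamlines and averages.} A streamline is a connected component of a level set of $\psi$. It is a periodic orbit, a centre (a local extremum of $\psi$), or a separatrix (a component containing a saddle).

On a family of periodic orbits we may use as coordinates the value $h$ of $\psi$ and the travel time $\tau$ from a transversal. The area element is $\rmd h \, \rmd \tau$. We denote the period by $T$, the frequency by $\Omega = 2\pi/T$, and the angle by $\theta = \Omega \tau$, so that $B = \Omega \partial_\theta$. We also put:
\begin{equation}
J(h) = \oint |\nabla \psi|^2 \rmd \tau, \quad \textrm{so that} \quad J'(h) = \oint \Delta \psi \, \rmd \tau .
\end{equation}

Let $P$ be averaging in $\theta$ and let $Q = 1 - P$. Then $P$ is the orthogonal projection onto the functions which are invariant under the flow. Let $V$ be the space of invariant functions in $\rmH^1(U)$. The averaged operator $A$ is the non-negative selfadjoint operator, in the range of $P$, associated with the form $\| \nabla v \|^2$ on $V$. On each family of periodic orbits:
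\begin{equation}\label{eq:A}
\int |\nabla v|^2 = \int |v'|^2 J \, \rmd h, \qquad A v = - (J v')'/T .
\end{equation}
The averaged equation of \cite{FreWen94} is $\dot v + \alpha A v = 0$.

We use the isochore Morse lemma \cite{ColVey79}: near a critical point there are smooth coordinates in which the area element is $\rmd x \, \rmd y$, and $\psi = \Phi((x^2+y^2)/2)$ or $\psi = \Phi(xy)$, with $\Phi$ smooth and $\Phi'(0) \neq 0$.

\paragraph{Regular bands.} On either side of a periodic orbit at level $\psi_0$ we put $s = |\psi - \psi_0|$ and $\rho(s) = 1$. Near a centre we let $(s, \theta)$ be polar coordinates in the above chart and put $\rho(s) = s$. In both cases $\Omega$ is a smooth function of $s \geq 0$, the area element is $\mu(s) \rmd s \, \rmd \theta$, and:
\begin{equation}\label{eq:metric}
\mu \ceq \rho, \qquad |\nabla u|^2 \ceq |\partial_s u|^2 + \rho^{-2} |\partial_\theta u|^2 .
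\end{equation}
The \emph{order} of the orbit, or of the centre, is the order of vanishing of $\Omega(s) - \Omega(0)$ at $s = 0$. For a centre it is at least $2$. Periodic orbits of order greater than $1$ are called shearless.

\emph{We suppose that all orders are finite, and denote the largest one by $m$.}

A \emph{regular band of order $n$} is an annulus $\{0 < s < s_0\}$ of the above kind, whose closure meets no separatrix, and on which $|\Omega'(s)| \ceq s^{n-1}$.

\paragraph{Singular bands.} A separatrix $S$, at level $\psi_0$, is a finite connected graph whose vertices are saddles. For small $s_0$, the component of $\{|\psi - \psi_0| < s_0\}$ containing $S$ consists of $S$ and finitely many annuli of periodic orbits. We call these \emph{singular bands}, assign them the order $1$, and put $s = |\psi - \psi_0|$ on them. Each edge of $S$ borders two bands, and consecutive edges at a saddle border a common band.

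For each edge we fix a smooth transversal and let it flow for one unit of time. This gives a \emph{box}, with smooth coordinates $(\psi - \psi_0, \tau) \in [-2s_0, 2s_0] \times [0,1]$. In each singular band we measure $\tau$ from one of these transversals. If $s_0$ is small we have, for $0 < s < 2 s_0$:
\begin{equation}\label{eq:sing}
T \ceq |\log s|, \qquad |\Omega'| \ceq \frac{1}{s T^2}, \qquad |\nabla \theta| \cleq \frac{1}{s}, \qquad J \ceq 1 .
\end{equation}
Indeed, the orbits of a band make a fixed positive number of passages through saddle charts $|x|, |y| \leq b$, and between these the travel times are smooth. In a chart, up to exchanging $x$ and $y$, the time elapsed since entry is $\log(b/|y|)/|\Phi'(xy)|$, with $|xy| \ceq s$ and $|y| \cgeq s$. Hence $|\nabla \tau| \cleq 1/s$ and $T = p(s) |\log s| + q(s)$, with $p$, $q$ smooth and $p(0) > 0$. Finally $J$ is the integral of $|\nabla \psi|$ with respect to arc length, which has a positive limit as $s \to 0$.

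By (\ref{eq:sing}) and our hypothesis, only finitely many streamlines have order greater than $1$. We can therefore decompose $U$, up to a null set, into finitely many regular and singular bands. The bands of order greater than $1$ may be chosen inside any given neighbourhood of the centres and shearless orbits.

\begin{remark}\label{rem:unbounded}
If there is a saddle, $P$ does not map $\rmH^1(U)$ to itself. Take $u \geq 0$ smooth, supported in a box and not identically zero on the separatrix. Then $Pu$ is $1/T$ times a smooth function of $s$, which is positive at $0$. Its derivative is of order $1/(sT^2)$, which is not square integrable.
\end{remark}

\paragraph{Examples.} For the cellular flow $\psi = \sin x \sin y$ on $(\bbR/2\pi\bbZ)^2$, the function $\xi = \cos x$ satisfies $\dot \xi^2 = (1 - \xi^2)(1 - h^2 - \xi^2)$ along trajectories. Therefore:
\begin{equation}
T(h) = 4 \int_0^{\pi/2} \left(1 - (1 - h^2) \sin^2 \phi \right)^{-1/2} \rmd \phi .
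\end{equation}
Since $T'(h) \neq 0$ for $0 < |h| \leq 1$, all periodic orbits have order $1$ and the centres have order $2$. Thus $m = 2$.

More generally, let $\psi$ be a real analytic Morse function on a flat torus. Every maximal family of periodic orbits has an end at a separatrix, since otherwise $U$ would be a sphere. So $\Omega$ is not constant on it. It is analytic, including at centres, where the normal form can be chosen analytic \cite{Vey77}. Hence all orders are finite.

\section{\label{sec:regular} A study of regular bands}

In this section and the next, we estimate $Qu$ in terms of $\nabla u$ and $(L - i\lambda) u$, uniformly in the real frequency $\lambda$. For $u \in D$ we use the notations:
\begin{equation}\label{eq:fg}
f = (L - i \lambda) u, \qquad g = (B - i \lambda) u = f + \alpha \Delta u .
\end{equation}
For any test function $v \in \rmH^1(U)$ we then have:
\begin{equation}\label{eq:test}
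|\langle g, v \rangle| \leq \| f \| \, \| v \| + \alpha \| \nabla u \| \, \| \nabla v \| .
\end{equation}

\paragraph{The Hilbert transform along the flow.} On a band we expand $u = \sum_k u_k(s) e^{ik\theta}$. The Fourier coefficients of $g$ are:
\begin{equation}
g_k = i a_k u_k, \qquad a_k(s) = k \Omega(s) - \lambda .
\end{equation}
With $\Theta_t$ the flow of $\beta$, the Hilbert transform at frequency $\lambda$ is:
\begin{equation}
\calH_\lambda u = \frac{1}{i \pi} \, \mathrm{p.v.} \int e^{-i \lambda t} \, u \circ \Theta_t \, \frac{\rmd t}{t} = \sum_k \sign(a_k) u_k e^{ik\theta} .
\end{equation}
The counterpart of the identity used in \cite{ChrHalSor14} is that, on the band:
\begin{equation}
\im \int g \, \overline{\calH_\lambda u} = 2 \pi \sum_k \int |a_k| \, |u_k|^2 \mu \, \rmd s .
\end{equation}
However $\calH_\lambda u$ cannot be inserted in (\ref{eq:test}), because it jumps across the resonant orbits, where some $a_k$ vanishes. We smooth the sign, as in \cite{Wei21}. We also let it vanish at the ends of the interval, so that each band can be treated separately.

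\begin{lemma}\label{lem:sign}
Let $I$ be a bounded interval and $0 < r \leq |I|/8$. Suppose that $\rho = 1$, or that $\rho(s) = s$ and $I = \,]0, s_0[$. Let $a$ be continuous and strictly monotone on the closure of $I$, with $|a(s) - a(s')| \geq \epsilon > 0$ whenever $|s - s'| \geq r$. Let $d$ be the distance to the set consisting of the endpoints of $I$ and the zero of $a$, if there is one, and put:
\begin{equation}
\sigma = \sign(a) \min \{ 1, d/r \} .
\end{equation}
Then $|\sigma| \leq 1$, $|\sigma'| \leq 1/r$ and $\sigma a \geq 0$. Moreover, for $w \in \rmH^1_{\mathrm{loc}}(I)$:
\begin{equation}
\int_I |w|^2 \rho \cleq r^2 \int_I |w'|^2 \rho + \frac{1}{\epsilon} \int_I \sigma a |w|^2 \rho .
\end{equation}
\end{lemma}
\begin{proof}
The properties of $\sigma$ are immediate. If $d(s) \geq r$, then $a$ is monotone and of constant sign on $]s-r, s+r[$, so that $\sigma(s) a(s) = |a(s)| \geq \epsilon$.

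Divide $I$ into intervals with lengths between $8r$ and $16r$. The set $\{d < r\}$ has length at most $6r$. Hence, in each of these intervals, $\{d \geq r\}$ carries a fixed fraction of the measure $\rho \, \rmd s$. On each of them the Poincar\'e inequality holds for this measure, with constant of order $r$: either $\rho$ varies by a bounded factor, or it is the inequality for radial functions on a disc. This bounds $w$ minus its mean, and the mean is then bounded by integrating over $\{d \geq r\}$. We sum over the intervals.
\end{proof}

\begin{proposition}\label{prop:reg}
Let $W$ be a regular band of order $n$ and put $\ell = \alpha^{1/(n+2)}$. For all $\lambda \in \bbR$ and $u \in D$:
\begin{equation}\label{eq:band}
\| Q u \|_W \cleq \ell \| \nabla u \| + \ell^{-n} \| (L - i \lambda) u \| .
\end{equation}
\end{proposition}
\begin{proof}
For $k \neq 0$ we have $|a_k(s) - a_k(s')| \cgeq |s - s'|^n$. Let $\sigma_k$ be given by Lemma \ref{lem:sign}, with $r = \ell$ and $\epsilon \ceq \ell^n$. Our test function is:
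\begin{equation}
v = \sum_{k \neq 0} \sigma_k u_k e^{ik\theta},
\end{equation}
extended by zero outside $W$. Put $X = \| Qu \|_W$. By (\ref{eq:metric}) and Parseval's identity, $v \in \rmH^1(U)$ and:
\begin{equation}
\| v \| \leq X, \qquad \| \nabla v \| \cleq \| \nabla u \| + X/\ell .
\end{equation}
We apply the lemma to each $u_k$, sum over $k \neq 0$, and use (\ref{eq:test}) with $\alpha = \ell^{n+2}$:
\begin{align}
X^2 & \cleq \ell^2 \| \nabla u \|^2 + \ell^{-n} \im \langle g, v \rangle \\
& \cleq \ell^2 \| \nabla u \|^2 + \ell^{-n} \| f \| X + \ell \| \nabla u \| X .
\end{align}
Young's inequality gives (\ref{eq:band}).
\end{proof}

The right hand side of (\ref{eq:band}) involves $u$ rather than $Qu$. This is why no commutator between $P$ and $\Delta$ has to be estimated.

\section{\label{sec:sing} Stability estimates near separatrices}

\paragraph{Two preliminary bounds.} The first one comes from the $\rmH^1$ energy estimate, which is used for a related purpose in \cite{CotDelElg20}.

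\begin{lemma}\label{lem:h2}
For all $\lambda \in \bbR$ and $u \in D$:
\begin{equation}
\| (B - i \lambda) u \| \cleq \| (L - i \lambda) u \| + \alpha^{1/2} \| \nabla u \| .
\end{equation}
\end{lemma}
\begin{proof}
Since $\int B |\nabla u|^2 = 0$, we have $|\re \langle \nabla B u, \nabla u \rangle| \cleq \| \nabla u \|^2$. The real part of $\langle f, - \Delta u \rangle$ therefore gives:
\begin{equation}
\alpha \| \Delta u \|^2 \cleq \| f \| \, \| \Delta u \| + \| \nabla u \|^2 .
\end{equation}
Hence $\alpha \| \Delta u \| \cleq \| f \| + \alpha^{1/2} \| \nabla u \|$, and we use (\ref{eq:fg}).
\end{proof}

The second one disposes of the orbits with very long periods. In a singular band, the layer $\{s < \alpha^2\}$ has area of order $\alpha^2 \Lambda$. The embedding of $\rmH^1$ in $\rmL^4$ gives:
\begin{equation}\label{eq:thin}
\| u \|_{\{s < \alpha^2\}} \cleq \alpha^{1/2} \Lambda^{1/4} \| u \|_{\rmH^1} .
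\end{equation}
Outside this layer we have $T \cleq \Lambda$. The norm on a single orbit will be denoted:
\begin{equation}
|u|_s^2 = \oint |u|^2 \rmd \tau = T(s) \sum_k |u_k(s)|^2 .
\end{equation}

\paragraph{The Hilbert transform on singular bands.} We now show that (\ref{eq:band}) holds up to the separatrix, with $n = 1$ and with no logarithmic loss.

\begin{proposition}\label{prop:sing}
Let $W$ be a singular band and put $\ell = \alpha^{1/3}$. For all $\lambda \in \bbR$ and $u \in D$:
\begin{equation}
\| Q u \|_W \cleq \ell \| \nabla u \| + \ell^{-1} \| (L - i \lambda) u \| .
\end{equation}
\end{proposition}
\begin{proof}
Denote the right hand side by $E$. Lemma \ref{lem:h2} gives:
\begin{equation}\label{eq:gE}
\| g \| \cleq \ell^{1/2} E .
\end{equation}
We shall repeatedly use that any fixed power of $\Lambda$ is small compared with $\ell^{-1/2}$.

\medskip
\noindent \emph{Reduction to resonant intervals.} By (\ref{eq:thin}), applied to $u$ minus its mean, the norm of $Qu$ on $\{s < \alpha^2\}$ is $\cleq E$. For $k \neq 0$ consider the interval:
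\begin{equation}
I_k = \{ s \in \,]0, 2 s_0[ \ : \ |a_k(s)| < \ell^{1/2} \} .
\end{equation}
Outside $I_k$ we have $|u_k| \leq \ell^{-1/2} |g_k|$. By (\ref{eq:gE}) these parts of $Qu$ have total norm $\cleq E$.

It remains to bound $u_k$ on $I_k$, for the finitely many $k \neq 0$ such that $I_k$ contains a point $s_k \in [\alpha^2, s_0]$. From now on sums are over these $k$. Put:
\begin{equation}\label{eq:kappa}
T_k = T(s_k), \qquad \kappa_k = \frac{|k|}{s_k T_k^2} \cgeq T_k^{3/2} \cgeq 1 .
\end{equation}
On $[s_k/2, 3s_k/2]$ we have $T \ceq T_k \cleq \Lambda$ and $|a_k'| \ceq \kappa_k$, by (\ref{eq:sing}). Since $\kappa_k s_k \cgeq \Lambda^{-2}$, the interval $I_k$ lies in the interior of this one, and $|I_k| \ceq \ell^{1/2}/\kappa_k$. On $I_k$ we also have, for every integer $j \neq k$, including $j = 0$:
\begin{equation}
|a_j| \geq \Omega - \ell^{1/2} \geq \Omega/2 > \ell^{1/2} .
\end{equation}
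So the intervals $I_k$ are disjoint, and:
\begin{equation}\label{eq:single}
| u - u_k e^{ik\theta} |_s \cleq \Lambda |g|_s \quad \textrm{for } s \in I_k .
\end{equation}

\medskip
\noindent \emph{A substitute for the Fourier coefficients.} We define:
\begin{equation}
w(s) = \int_0^1 u(s, \tau) e^{-i \lambda \tau} \rmd \tau .
\end{equation}
The integral is taken inside a box, and its phase does not depend on $s$. Therefore, uniformly in $\lambda$:
\begin{equation}\label{eq:wprime}
\int_0^{2 s_0} |w'|^2 \rmd s \cleq \| \nabla u \|^2 .
\end{equation}
On $I_k$ we have $e^{ik\theta} e^{-i\lambda\tau} = e^{i a_k \tau}$, which differs from $1$ by at most $\ell^{1/2}$ for $\tau \in [0,1]$. With (\ref{eq:single}) this gives $|w - u_k| \leq \ell^{1/2} |u_k| + C \Lambda |g|_s$. Changing $C$, we deduce that on $I_k$:
\begin{equation}\label{eq:wu}
|w - u_k| \leq \tfrac{1}{4} |w| + C \Lambda |g|_s, \qquad |w|^2 \leq 2 \re (u_k \overline w) + C \Lambda^2 |g|_s^2 .
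\end{equation}
Since $\Lambda^{3/2} \| g \| \cleq E$, it now suffices to prove $X \cleq E$, where:
\begin{equation}
X^2 = \sum_k \int_{I_k} |w|^2 T \, \rmd s .
\end{equation}

\medskip
\noindent \emph{The test function.} Let $\sigma_k$ be given by Lemma \ref{lem:sign} on $I_k$, with $a = a_k$, $\rho = 1$ and:
\begin{equation}
r_k = \min \{ \ell \kappa_k^{-1/3}, |I_k|/8 \}, \qquad \epsilon \ceq \kappa_k r_k .
\end{equation}
From (\ref{eq:kappa}) we get $T_k r_k^2 \cleq \ell^2$ and $\ell \cleq \kappa_k r_k \cleq \ell^{1/2}$. We extend $\sigma_k$ by zero and put:
\begin{equation}
v = \sum_k v_k, \qquad v_k = \frac{1}{\kappa_k r_k} \, \sigma_k \, w \, e^{ik\theta} .
\end{equation}
We multiply the inequality of the lemma by $T_k$ and sum. Using (\ref{eq:wprime}), and then (\ref{eq:wu}) together with $0 \leq \sigma_k a_k \leq \ell^{1/2}$, we obtain:
\begin{align}
X^2 & \cleq \ell^2 \| \nabla u \|^2 + \sum_k \frac{1}{\kappa_k r_k} \int_{I_k} \sigma_k a_k |w|^2 T \, \rmd s \\
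& \cleq \ell^2 \| \nabla u \|^2 + |\im \langle g, v \rangle| + \ell^{-1/2} \Lambda^3 \| g \|^2 \\
& \cleq E^2 + |\langle g, v \rangle| . \label{eq:X}
\end{align}

Write $v = v^\sharp + v^\flat$, where $v^\flat$ collects the indices for which $r_k = |I_k|/8$. For these $\kappa_k r_k \ceq \ell^{1/2}$. Hence $\| v^\flat \| \cleq \ell^{-1/2} X$, and (\ref{eq:gE}) gives $|\langle g, v^\flat \rangle| \cleq E X$.

For the other indices $r_k = \ell \kappa_k^{-1/3}$. On $I_k$ we have $|k \nabla \theta| \cleq \kappa_k T_k^2 \cleq 1/r_k$, because $\kappa_k r_k T_k^2 \cleq \ell^{1/2} \Lambda^2$. Therefore:
\begin{equation}
\alpha |\nabla v_k| \cleq \frac{\ell^3}{\kappa_k r_k} \left( |w'| + \frac{|w|}{r_k} \right) = \ell^2 \kappa_k^{-2/3} |w'| + \ell \kappa_k^{-1/3} |w| .
\end{equation}
We integrate the square against $T \, \rmd s$. In the first term the factor $T$ is absorbed by (\ref{eq:kappa}). This gives:
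\begin{equation}
\alpha \| \nabla v^\sharp \| \cleq \ell^2 \| \nabla u \| + \ell X, \qquad \| v^\sharp \| \cleq X/\ell .
\end{equation}
By (\ref{eq:test}), $|\langle g, v^\sharp \rangle| \cleq E^2 + EX$. Now (\ref{eq:X}) reads $X^2 \cleq E^2 + EX$, so that $X \cleq E$.
\end{proof}

\paragraph{Approximation by invariant functions.} In view of Remark \ref{rem:unbounded} we also need a substitute for $P$. In the rest of this section $\eta = \alpha^{1/2}$, which is the width of the boundary layers at separatrices, see for instance \cite{NovPapRyz05}. For $u \in \rmH^1(U)$, and $v$ in the domain of $A$, we put:
\begin{align}
[u] & = \| B u \| + \alpha^{1/2} \| \nabla u \|, \\
N(v) & = \| A v \| + \alpha^{-1/4} \| \nabla v \|^{1/2} \| A v \|^{1/2} .
\end{align}

\begin{proposition}\label{prop:approx}
For each $u \in \rmH^1(U)$ there is $\phi \in V$ such that:
\begin{equation}
\| u - \phi \| + \alpha^{1/2} \| \nabla (u - \phi) \| \cleq \Lambda [u] .
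\end{equation}
In particular $\| Q u \| \cleq \Lambda [u]$.
\end{proposition}
\begin{proof}
We subtract the mean of $u$ and use a fixed smooth partition of unity by invariant functions. It commutes with $B$, and the pieces have $\rmH^1$ norms $\cleq \| \nabla u \|$. For the piece supported away from the separatrices we take $\phi = Pu$, since there $P$ is bounded in $\rmH^1$ and $\| Qu \| \cleq \| Bu \|$. So we may suppose that $u$ has compact support in the union of one separatrix, at level $\psi_0 = 0$ say, and its bands.

For each edge $e$, define $w_e(h) = \int_0^1 u(h, \tau) \rmd \tau$ in the corresponding box. The norm of $w_e$ in $\rmH^1(-s_0, s_0)$ is $\cleq \| \nabla u \|$. On almost every orbit that crosses the box we have:
\begin{equation}\label{eq:osc}
|u - w_e| \leq T^{1/2} |Bu|_s .
\end{equation}
Suppose that $e$ and $e'$ border the same band. Using (\ref{eq:osc}) on an orbit with $\eta < s < 2\eta$ and $|Bu|_s \leq \eta^{-1/2} \| Bu \|$, we get:
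\begin{equation}\label{eq:mismatch}
|w_e(0) - w_{e'}(0)| \cleq \eta^{1/2} \| \nabla u \| + \eta^{-1/2} \Lambda^{1/2} \| Bu \| \cleq \eta^{-1/2} \Lambda^{1/2} [u] .
\end{equation}
As the separatrix is connected, this extends to all pairs of edges.

Let $c_0$ be one of the values $w_e(0)$. On each band we choose a bordering edge $e$ and put:
\begin{equation}
\phi = w_e + (c_0 - w_e(0)) \max \{ 0, 1 - s/\eta \} .
\end{equation}
Outside the bands we put $\phi = 0$. On each band $\phi$ is an $\rmH^1$ function of $s$, with value $c_0$ at $s = 0$. Approximating these by smooth functions equal to $c_0$ near $s = 0$, and using (\ref{eq:A}) with $J \ceq 1$, we see that $\phi \in V$. From (\ref{eq:mismatch}) we get $\eta \| \nabla \phi \| \cleq \Lambda^{1/2} [u]$.

The second term in $\phi$ lives on a set of area $\cleq \eta \Lambda$, so its norm is $\cleq \Lambda [u]$. By (\ref{eq:osc}) the norm of $u - w_e$ on $\{s > \alpha^2\}$ is $\cleq \Lambda \| Bu \|$. On $\{s < \alpha^2\}$ we use (\ref{eq:thin}) and $\sup |w_e| \cleq \| \nabla u \|$.
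\end{proof}

Functions in the domain of $A$ may have kinks along separatrices. We flatten them there.

\begin{proposition}\label{prop:smooth}
For each $v$ in the domain of $A$ there is $\tilde v \in V \cap D$ such that:
\begin{equation}
\alpha^{-1/2} \| \nabla (v - \tilde v) \| + \| \Delta \tilde v \| \cleq \Lambda N(v) .
\end{equation}
\end{proposition}
\begin{proof}
The Poincar\'e inequality gives $\| \nabla v \| \cleq \| Av \|$. On each maximal family of periodic orbits, the flux $F = J v'$ satisfies $F' = - T A v$, derivatives being taken in $h$. Testing with elements of $V$ which equal $1$ near a centre, or near a boundary component, shows that $F$ vanishes there. We have $\Delta v = v'' |\nabla \psi|^2 + v' \Delta \psi$, with $|\nabla \psi|^2 \cleq J$ and $|J'| \cleq T$. Hence:
\begin{equation}\label{eq:lap}
|\Delta v| \cleq T |Av| + T |F|/J .
\end{equation}
On regular bands this gives $\| \Delta v \|_W \cleq \| Av \|$. At a centre, where $J \ceq |h - \psi_0|$, we use Hardy's inequality for $F$.

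Let $K$ be the supremum of $|F|$ over the singular bands. It is finite, since $F'$ is integrable. Integrating over these bands, and splitting the last integral at $s = \alpha^2$, we have:
\begin{align}
K^2 & \cleq \int |F|^2 + \int |F| \, |F'| \cleq \| \nabla v \|^2 + \| Av \| \left( \int |F|^2 T \right)^{1/2} \\
& \cleq \| \nabla v \|^2 + \Lambda^{1/2} \| Av \| \left( \| \nabla v \| + \alpha K \right) .
\end{align}
It follows that:
\begin{equation}\label{eq:K}
\eta^{-1/2} K \cleq \Lambda^{1/4} N(v) .
\end{equation}
By (\ref{eq:lap}), and since $T^3$ is integrable, the norm of $\Delta v$ on the part $\{s > \eta\}$ of a singular band is $\cleq \Lambda \| Av \| + K$.

Because $v$ is $\rmH^1$ across each edge, it has the same limit $c_0$ at $s = 0$ on all the bands of a given separatrix. Moreover $|v - c_0| \cleq K s$ and $|\nabla v| \cleq K$ on these bands. Fix a smooth $\chi$, equal to $0$ on $[0,1]$ and to $1$ on $[2, \infty[$. We put $\tilde v = c_0 + \chi(s/\eta)(v - c_0)$ on singular bands, and $\tilde v = v$ elsewhere.

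From (\ref{eq:A}) we get $\| \nabla (v - \tilde v) \| \cleq \eta^{1/2} K$. The terms of $\Delta \tilde v$ containing derivatives of $\chi$ are $\cleq K/\eta$, on a set of area $\cleq \eta \Lambda$. Therefore:
\begin{equation}
\eta^{-1} \| \nabla (v - \tilde v) \| + \| \Delta \tilde v \| \cleq \Lambda \| Av \| + \Lambda^{1/2} \eta^{-1/2} K,
\end{equation}
and we apply (\ref{eq:K}). Finally, centres have zero capacity, so they do not contribute to the distribution $\Delta \tilde v$. The normal derivative of $\tilde v$ vanishes on $\partial U$, as $F$ does. Elliptic regularity gives $\tilde v \in D$.
\end{proof}

\begin{corollary}\label{cor:cons}
For $u \in \rmH^1(U)$ and $v$ in the domain of $A$:
\begin{equation}
| \langle \nabla u, \nabla v \rangle - \langle u, A v \rangle | \cleq \Lambda^2 [u] N(v) .
\end{equation}
\end{corollary}
\begin{proof}
The expression vanishes when $u \in V$. With $\phi$ and $\tilde v$ as above, it therefore equals:
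\begin{equation}
\langle \nabla (u - \phi), \nabla (v - \tilde v) \rangle - \langle u - \phi, \Delta \tilde v + A v \rangle .
\end{equation}
We apply Propositions \ref{prop:approx} and \ref{prop:smooth}.
\end{proof}

\section{\label{sec:av} Averaging}

We now compare the two evolutions, by way of their resolvents. We put:
\begin{equation}
\delta = \alpha^{m/(m+2)}, \qquad R(z) = (z + L)^{-1}, \qquad R_0(z) = (z + \alpha A)^{-1} P .
\end{equation}
As $L$ has compact resolvent, $R(z)$ exists whenever $z + L$ is injective.

\point We start with real frequencies $|\lambda| \geq \delta^{1/2}$, in the notations (\ref{eq:fg}). All bands have order at most $m$, so Propositions \ref{prop:reg} and \ref{prop:sing} give:
\begin{equation}
\| Q u \| \cleq (\alpha/\delta)^{1/2} \| \nabla u \| + \delta^{-1} \| f \| .
\end{equation}
Since $Pg = - i \lambda P u$, Lemma \ref{lem:h2} gives the same bound for $\| Pu \|$. By (\ref{eq:energy}) we have $\alpha \| \nabla u \|^2 \leq \| f \| \, \| u \|$. We deduce:
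\begin{equation}\label{eq:high}
\| R(i \lambda) \| \cleq \delta^{-1} \quad \textrm{for } |\lambda| \geq \delta^{1/2} .
\end{equation}

\point Next we consider complex $z$ such that:
\begin{equation}\label{eq:sector}
0 < |z| \leq \delta^{1/2}, \qquad |\arg z| \leq 3\pi/4 .
\end{equation}
For $v = R_0(z) y$, the spectral theorem bounds $|z| \, \| v \|$, $\alpha \| Av \|$ and $(\alpha |z|)^{1/2} \| \nabla v \|$ by a constant times $\| y \|$. Hence:
\begin{equation}\label{eq:Nv}
\alpha N(R_0(z) y) \cleq |z|^{-1/4} \| y \| .
\end{equation}
Given $u \in D$, put $f = (z + L) u$, $v = R_0(z) f$ and $d = u - v$. For all $\zeta \in \rmH^1(U)$:
\begin{equation}\label{eq:error}
z \langle d, \zeta \rangle + \langle B d, \zeta \rangle + \alpha \langle \nabla d, \nabla \zeta \rangle = \langle f, Q \zeta \rangle - \alpha \left( \langle \nabla v, \nabla \zeta \rangle - \langle A v, \zeta \rangle \right) .
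\end{equation}
By Proposition \ref{prop:approx}, Corollary \ref{cor:cons} and (\ref{eq:Nv}), the right hand side is $\cleq G [\zeta]$ in modulus, where:
\begin{equation}
G = \Lambda^2 |z|^{-1/4} \| f \| .
\end{equation}
Taking $\zeta = d$ and real parts gives:
\begin{equation}
\alpha \| \nabla d \|^2 \cleq |z| \, \| d \|^2 + G [d] .
\end{equation}
To bound $Bd$, let $\tilde v$ be given by Proposition \ref{prop:smooth}. Then $Bd = B(u - \tilde v)$ and $L(u - \tilde v) = f - zv - zd + \alpha \Delta \tilde v$. Lemma \ref{lem:h2}, applied to $u - \tilde v$ with $\lambda = 0$, gives:
\begin{equation}
\| B d \| \cleq G + |z| \, \| d \| + \alpha^{1/2} \| \nabla d \| .
\end{equation}
From the last two estimates we get:
\begin{equation}\label{eq:dbr}
[d] \cleq G + |z|^{1/2} \| d \| .
\end{equation}

\point The $\rmL^2$ norm of $d$ is obtained by duality. Take $\zeta = R_0(\overline z) d$ in (\ref{eq:error}). As $\zeta \in V$, both the convective term and the right hand side vanish. Therefore:
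\begin{equation}
\| P d \|^2 = z \langle d, \zeta \rangle + \alpha \langle d, A \zeta \rangle = \alpha \left( \langle d, A \zeta \rangle - \langle \nabla d, \nabla \zeta \rangle \right) .
\end{equation}
By Corollary \ref{cor:cons} and (\ref{eq:Nv}) with $y = Pd$, this is $\cleq \Lambda^2 |z|^{-1/4} [d] \, \| Pd \|$. We also have $\| Qd \| \cleq \Lambda [d]$. Inserting (\ref{eq:dbr}):
\begin{equation}
\| d \| \cleq \Lambda^4 |z|^{-1/2} \| f \| + \Lambda^2 |z|^{1/4} \| d \| .
\end{equation}
Since $\Lambda^2 \delta^{1/8}$ tends to $0$ with $\alpha$, the last term can be absorbed. We conclude that $R(z)$ exists on the set (\ref{eq:sector}), with:
\begin{equation}\label{eq:low}
\| R(z) - R_0(z) \| \cleq \Lambda^4 |z|^{-1/2}, \qquad \| R(z) \| \cleq |z|^{-1} .
\end{equation}

\point We return to the time variable. By (\ref{eq:high}) and (\ref{eq:low}) we have $\| R(i\lambda) \| \cleq 1/\delta$ for all $|\lambda| \geq \delta$. A Neumann series gives $c \in \,]0,1[$, independent of $\alpha$, such that $\| R(z) \| \cleq 1/\delta$ for $|\re z| \leq c \delta$ and $|\im z| \geq \delta$.

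Let $t \geq 1/(c\delta)$. We use the contour $\Gamma = \Gamma_1 \cup \Gamma_2$, oriented upwards, where:
\begin{itemize}
\item $\Gamma_1$ is the arc $|z| = 1/t$, $|\arg z| \leq 3\pi/4$, together with the two segments joining its ends to the points $c \delta (-1 \pm i)$,
\item $\Gamma_2$ consists of the two half-lines $\re z = - c \delta$, $|\im z| \geq c \delta$.
\end{itemize}
Both resolvents are analytic on $\Gamma$ and to its right. For fixed $\alpha$ they decay like $1/|z|$ in vertical strips. We may therefore move the Laplace inversion integral to $\Gamma$:
\begin{equation}
e^{-tL} - e^{-\alpha t A} P = \frac{1}{2 \pi i t} \int_\Gamma e^{tz} \left( R(z)^2 - R_0(z)^2 \right) \rmd z .
\end{equation}
On $\Gamma_1$, (\ref{eq:low}) gives $\| R^2 - R_0^2 \| \cleq \Lambda^4 |z|^{-3/2}$. So $\Gamma_1$ contributes $\cleq \Lambda^4 t^{-1/2}$.

On $\Gamma_2$ we use the Plancherel argument of the Gearhart-Pr\"uss theorem, as in \cite{HelSjo10}. There $\| R(z) \| \cleq 1/\delta$, so the resolvent identity gives $\| R(z) y \| \cleq \| R(\delta + i \im z) y \|$. Hence:
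\begin{equation}
\int_{\Gamma_2} \| R(z) y \|^2 |\rmd z| \cleq \int_0^\infty e^{-2 \delta t'} \| e^{-t'L} y \|^2 \rmd t' \cleq \delta^{-1} \| y \|^2 .
\end{equation}
The same holds for $R(z)^*$. By the Cauchy-Schwarz inequality:
\begin{equation}
\int_{\Gamma_2} | \langle R(z)^2 y, y' \rangle | \, |\rmd z| \cleq \delta^{-1} \| y \| \, \| y' \| .
\end{equation}
For $R_0$ this bound follows from $\| R_0(z) \| \cleq 1/|z|$. So $\Gamma_2$ contributes $\cleq e^{-c \delta t}/(\delta t) \cleq e^{-c\delta t}$.

For $t \leq 1/(c\delta)$ we simply use that both evolutions have norm at most $1$.

\point We check that the time scale is optimal. In a regular band of order $n$, put $\ell = \alpha^{1/(n+2)}$ and:
\begin{equation}
u = \chi(s/\ell) e^{i\theta}, \qquad \lambda = \Omega(0),
\end{equation}
where now $\chi$ is a fixed non-zero smooth function supported in $]1,2[$. Then $Qu = u$. We have $\| (B - i\lambda) u \| \cleq \ell^n \| u \|$ and $\alpha \| \Delta u \| \cleq \alpha \ell^{-2} \| u \| = \ell^n \| u \|$. Duhamel's formula gives:
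\begin{equation}\label{eq:quasi}
\| e^{-tL} u - e^{-i\lambda t} u \| \cleq \alpha^{n/(n+2)} t \, \| u \| .
\end{equation}
Using this with $n = m$, together with the previous point, we have proved:

\begin{theorem}\label{theo:main}
Let $\psi$ be a Morse function as in \S \ref{sec:setup}, whose centres and periodic orbits have finite orders, the largest being $m$. Put $\delta = \alpha^{m/(m+2)}$. There are positive constants $\alpha_0$, $c$ and $C$, depending only on $U$ and $\psi$, such that for $0 < \alpha \leq \alpha_0$ and all $t > 0$, in the operator norm of $\rmL^2(U)$:
\begin{equation}\label{eq:main}
\| e^{-tL} - e^{-\alpha t A} P \| \leq C \left( e^{-c \delta t} + |\log \alpha|^4 \, t^{-1/2} \right),
\end{equation}
and:
\begin{equation}
\| Q e^{-tL} Q \| \geq 1 - C \delta t .
\end{equation}
In particular, the first time at which $\| e^{-tL} Q \| \leq 1/2$ is bounded above and below by constant multiples of $\alpha^{-m/(m+2)}$. The same is true for $\| Q e^{-tL} \|$.
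\end{theorem}

\begin{remark}
On the diffusive time scale, $t \geq t_0/\alpha$ with $t_0 > 0$ fixed, (\ref{eq:main}) gives the averaging principle with an error of order at most $\alpha^{1/2} |\log \alpha|^4$, for arbitrary initial values in $\rmL^2(U)$.
\end{remark}

\begin{remark}
We do not claim that the second term in (\ref{eq:main}) is optimal, but if there is a saddle it cannot be omitted. Suppose it could, and let $Av = \omega v$. For small $\alpha$ we have $\alpha \omega < c \delta$, so $e^{\alpha \omega t} e^{-tL} v$ tends to $v$ as $t \to \infty$. The limit is then fixed by this semigroup, which means that $Lv = \alpha \omega v$, that is, $-\Delta v = \omega v$. The eigenfunctions of $A$ form a basis of the range of $P$. So $P$ would commute with $\Delta$ and be bounded in $\rmH^1(U)$, contradicting Remark \ref{rem:unbounded}.
\end{remark}

\point The rate $\delta$ is set by the most degenerate streamlines. We finish by showing that each band is averaged at its own rate. Let $W$ be a band of order $n$, regular or singular, and put $\gamma = \alpha^{n/(n+2)}$.

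Take $u_0 \in D$ with zero mean, so that $u(t) = e^{-tL} u_0$ decays exponentially in $D$. Let $v(t) = (1 - e^{-\gamma t}) u(t)$ for $t \geq 0$, and $v(t) = 0$ for $t < 0$. Then $\dot v + L v$ equals $\gamma e^{-\gamma t} u$ for $t > 0$, and has no mass at $t = 0$. We take the Fourier transform in time and apply Proposition \ref{prop:reg} or \ref{prop:sing} at each frequency. By Plancherel's theorem and (\ref{eq:energy}):
\begin{equation}
\int_0^\infty \| Q v \|_W^2 \cleq \frac{\alpha}{\gamma} \int_0^\infty \| \nabla u \|^2 + \int_0^\infty e^{-2\gamma t} \| u \|^2 \cleq \frac{1}{\gamma} \| u_0 \|^2 .
\end{equation}
The difference $u - v = e^{-\gamma t} u$ obeys the same bound. Since $Q$ annihilates constants, the estimate for $Qu$ extends by density to all $u_0 \in \rmL^2(U)$.

A matching lower bound follows from (\ref{eq:quasi}), since any singular band contains a regular band of order $1$. Thus we get:

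\begin{theorem}\label{theo:local}
Under the hypotheses of Theorem \ref{theo:main}, for any band $W$ of order $n$:
\begin{equation}
\sup_{\| u_0 \| = 1} \int_0^\infty \| Q e^{-tL} u_0 \|_W^2 \, \rmd t \ceq \alpha^{-n/(n+2)} .
\end{equation}
In particular, let $W$ instead be the complement of a fixed neighbourhood of the centres and shearless orbits. It may contain all the separatrices. Then the left hand side is $\cleq \alpha^{-1/3}$.
\end{theorem}

\begin{corollary}
For the cellular flow $\psi = \sin x \sin y$, the time needed to halve the $\rmL^2$ norm of all initial values with zero streamline averages is of exact order $\alpha^{-1/2}$. Outside any fixed small neighbourhood of the four centres, the averaging time, in the sense of Theorem \ref{theo:local}, is of exact order $\alpha^{-1/3}$.
\end{corollary}

\end{document}
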